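# The sharp exponent in Krylov's estimate: a parabolic version of Pucci's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact range of $p$ in Krylov's $L_p$ estimate for uniformly nondegenerate Itô processes, and in the parabolic Aleksandrov maximum principle. If the eigenvalues of the diffusion matrix lie in $[\delta,\delta^{-1}]$, the estimate holds if and only if
$$p>1+d\,\max\Big\{\frac12,\ \frac{1-\delta}{1+\delta}\Big\}.$$
We prove this for every $\delta$ when $d\le4$, and for $\delta\le1/(d-1)$ in higher dimensions. When ellipticity is measured through the trace, as in Pucci's conjecture, we find the exact range for all dimensions and all ellipticity constants. A drift in the critical space $L_{d+2}$, of any size, does not change the range.

## 1. Introduction

Let
$$x_t=x_0+\int_0^t\sigma_s\,dW_s+\int_0^tb_s\,ds$$
be an Itô process in $\mathbb R^d$, $d\ge1$. We assume that the coefficients are progressively measurable, that $b$ is a.s. locally integrable, and that $a_t=\frac12\sigma_t\sigma_t^*$ is bounded and uniformly positive. Krylov's estimate bounds $E\int_0^Tf(t,x_t)\,dt$ by $N\|f\|_{L_p}$. Equivalently, it bounds the Green's function of the process in $L_{p/(p-1)}$. It underlies the theory of stochastic equations and of fully nonlinear equations with measurable coefficients. We ask for which $p$ it holds.

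### Previous results

The estimate holds for $p\ge d+1$ by Krylov [K1]; see also Tso [Ts]. The method of Fabes and Stroock [FS] lowers the exponent to $d+1-\varepsilon$; see [Ca, CFKS]. Krylov [K4] obtained such an improvement for time-independent $f$ and drift in $L_d$, and this was extended in [K5, DK]. In these results $\varepsilon$ comes from a reverse Hölder inequality and is not identified. The case $d=1$ is studied in the recent preprint [DL], and I claim no priority in that case.

For elliptic equations, Pucci [Pu] conjectured the sharp exponent in 1966. The conjecture was proved in the plane in [AIM] and for integer exponents in [KT]. It was proved in general in 2026 by Chen, Trudinger and Wang [CTW] and by Hung and Wu [HW]. The paper [CTW] also treats two-sided eigenvalue bounds. To my knowledge, the sharp parabolic exponent was not known for these ellipticity classes in any dimension $d\ge2$.

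### The result

For $K\ge1$ consider two classes of symmetric $d\times d$ matrices:
$$\mathcal S_K=\{I\le a\le KI\},\qquad \mathcal P_K=\{a\ge I,\ \operatorname{tr}a\le K+d-1\}\subset\mathcal S_K .$$
The second corresponds to Pucci's normalization. Multiplying a class by a constant only rescales time, so the class $\mathbb S_\delta$ of [K4] corresponds to $\mathcal S_K$ with $K=\delta^{-2}$. Put
$$p_*(K)=\max_{\theta\ge0}\Big(\frac{\theta}{\theta+d}+\frac{dK}{\theta+d-1+K}\Big)=
\begin{cases}1+d\,\dfrac{\sqrt K-1}{\sqrt K+1},&K\ge(d-1)^2,\\[3mm] \dfrac{dK}{K+d-1},&K\le(d-1)^2.\end{cases}\tag{1.1}$$
This function increases continuously from $1$ to $d+1$. It equals $d-1$ where the two formulas meet.

Let $C_R=(0,R^2)\times B_R$, and let $\partial'C_R$ be the part of its boundary where $t=R^2$ or $|x|=R$.

**Theorem 1.** *Let $\mathcal A=\mathcal P_K$ with $d$ and $K$ arbitrary, or let $\mathcal A=\mathcal S_K$ with $d\le4$ or $K\ge(d-1)^2$. Set*
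$$p_0=\max\{1+d/2,\ p_*(K)\}.$$

*(a) Let $p_0<p<\infty$. Suppose that $a_t\in\mathcal A$ and $|b_t|\le\mathfrak b(t,x_t)$, where $\mathfrak b\in L_{d+2}(\mathbb R^{d+1})$ is Borel. Then for all $T>0$ and all Borel $f\ge0$,*
$$E\int_0^Tf(t,x_t)\,dt\le N\,T^{1-\frac{d+2}{2p}}\|f\|_{L_p(\mathbb R^{d+1})},\qquad N=N(d,K,p,\|\mathfrak b\|_{L_{d+2}}).$$

*(b) Let $p_0<p<\infty$ and $Lu=u_t+a:D^2u+b\cdot Du$, where $a:C_R\to\mathcal A$ is measurable and $b\in L_{d+2}(C_R)$. Then for $u\in W^{1,2}_p(C_R)$,*
$$\sup_{C_R}u\le\sup_{\partial'C_R}u+NR^{2-\frac{d+2}p}\|(Lu)_-\|_{L_p(C_R)},\qquad N=N(d,K,p,\|b\|_{L_{d+2}}).$$

*(c) For $1\le p\le p_0$ both estimates fail, even for smooth coefficients $a(t,x)$ and zero drift.*

In particular, for $d\le4$ the class $\mathcal S_K$ admits the same exponents as Brownian motion exactly when $K\le9$.

One case is not settled here. For $\mathcal S_K$ with $d\ge5$ and $K<(d-1)^2$, the theorem places the critical exponent in $[p_0,d-1]$ but does not determine it in general. Also, $L_{d+2}$ is the scale-invariant parabolic counterpart of the drift space $L_d$ of [K4], but it does not contain that space.

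### Method and credit

Šverák [Sv] first used Morse theory to obtain integral inequalities for Hessians. The paper [CTW] combines Morse inequalities, a Mellin transform and an obstacle problem. For $p<d$ we follow this scheme and use their integrand. Guerra [Gu] used separating saddle points for Hessian inequalities in the plane, and we use them too.

The new ingredients are:

- Morse inequalities for the matrix $\operatorname{diag}(u_t,D^2u)$, which is not a Hessian (Section 3);
- an integrand for $p>d$ that couples time to one space direction at a time (Section 4);
- a reduction to three eigenvalues, which produces the convex cone needed for $p<d$ (Section 5).

## 2. A periodic inequality

Put $n=d+1$, $z=(t,x)$ and
$$\mathcal Xu=\operatorname{diag}(u_t,D^2u).$$
We write block matrices of this form as $X=(\tau,M)$. "Periodic" means periodic under $T\mathbb Z\times\mathbb Z^d$ for some $T>0$, and $\langle\cdot\rangle$ is the average over a period. The core of the paper is the following statement.

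**Proposition 2.** *Suppose that $p=p_*(K)>1+d/2$ is not an integer. Let $\mathcal A=\mathcal P_K$, or let $\mathcal A=\mathcal S_K$ and $p>d-1$. There are $c,\gamma>0$ such that for every smooth periodic $\phi$, the field $X=(\tau,M)=I+\mathcal X\phi$ satisfies*
$$\big\langle |X|^p\,\mathbf 1\{c\tau+\min_{a\in\mathcal A}a:M\ge0\}\big\rangle\ge\gamma .$$

It is proved in Sections 3–5. We use it through the next corollary, in which
$$H(\tau,M)=\tau+\min_{a\in\mathcal A}a:M .$$

**Corollary 3.** *Let $\mathcal A$ be as in Theorem 1 and let $p>p_0$. For every periodic $\phi\in C^{1,2}$ and every $m_0>0$,*
$$m_0\le N(d,K,p)\,\big\langle H(\mathcal X(m_0t+\phi))_+^p\big\rangle^{1/p}.$$

*Proof.* We may assume that $\phi$ is smooth. By Hölder's inequality we may decrease $p$, and so assume that $p=p_*(K')$ is not an integer, where $K'>K$. If $\mathcal A=\mathcal S_K$, then $p>d-1$.

Let $\mathcal A'$ be the class of the same type with constant $K'$. Choose $\lambda<1$ so that $\mathcal A$ lies in the interior of $\lambda\mathcal A'$. On the closed cone $\{\tau+\lambda\min_{\mathcal A'}a:M\ge0\}$ the function $H$ is positive away from the origin. Hence $|X|\le NH(X)$ on this cone.

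Apply Proposition 2 for $\mathcal A'$ and rescale time by the factor $c\lambda$. With $A=(c\lambda,I)$, homogeneity then gives
$$\langle H(rA+\mathcal X\phi)_+^p\rangle\ge\gamma'r^p\qquad(r>0).$$
For $r=m_0/(c\lambda+dK)$ we have $H(rA+\mathcal X\phi)\le m_0+H(\mathcal X\phi)=H(\mathcal X(m_0t+\phi))$. ∎

## 3. Parabolic Morse inequalities

The index $\operatorname{ind}X$ of a symmetric $n\times n$ matrix is its number of negative eigenvalues. For $m\ge0$ let
$$h_m(X)=(-1)^m\det X\cdot\mathbf 1\{\operatorname{ind}X\le m\}.$$
This function is locally Lipschitz, because the indicator switches only where $\det X=0$.

For a diagonal matrix $A=\operatorname{diag}(A_0,\dots,A_d)$ put $Q_A=A_0t+\frac12\sum_{i\ge1}A_ix_i^2$. Let $w=Q_A+\phi$, where $\phi$ is smooth and compactly supported in an open box $O$. Fix $\varepsilon>0$ and define
$$\mathcal X_\varepsilon w=\begin{pmatrix}w_t+\varepsilon w_{tt}&\sqrt\varepsilon\,Dw_t^{\,T}\\ \sqrt\varepsilon\,Dw_t&D^2w\end{pmatrix},\qquad G=(w+\varepsilon w_t-x\cdot Dw,\ Dw).$$
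For $y=(y_0,y')\in\mathbb R\times\mathbb R^d$ let
$$\Psi^y(t,x)=e^{t/\varepsilon}\big(w(t,x)-y_0-y'\cdot x\big).$$
Direct differentiation gives three facts.

- A point $z$ is critical for $\Psi^y$ exactly when $G(z)=y$.
- At such a point the full $n\times n$ Hessian of $\Psi^y$ is $e^{t/\varepsilon}J(\mathcal X_\varepsilon w)J$, where $J=\operatorname{diag}(\varepsilon^{-1/2},I)$. So it has the same index as $\mathcal X_\varepsilon w$.
- The Jacobian determinant of $G$ is $\det\mathcal X_\varepsilon w$. To see this, add $x_i$ times the row of $D_iw$ to the first row, for each $i$.

Put $\psi_z=\Psi^{G(z)}-\Psi^{G(z)}(z)$. Call $z$ a *loop point* of $w$ if there is a vector $v$ with the following two properties:

- $\partial_v^2\psi_z(z)<0$;
- for all small $\rho>0$, the points $z\pm\rho v$ lie in the same component of $\{\psi_z<0\}$.

Let $\Lambda(w)$ be the set of loop points. It contains every point of index at least $2$ and no point of index $0$. It is open, because a compact connecting path in $\{\psi_z<0\}$ survives small changes of $z$.

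For diagonal $P\ge0$ we have
$$\Lambda(w)\subset\Lambda(w-Q_P).\tag{3.1}$$
Indeed, $\psi_z$ depends linearly on $w$. For $w=Q_P$ and $z=(\bar t,\bar x)$ it equals
$$P_0\big[e^{t/\varepsilon}(t-\bar t-\varepsilon)+\varepsilon e^{\bar t/\varepsilon}\big]+\tfrac12e^{t/\varepsilon}\sum_{i\ge1}P_i(x_i-\bar x_i)^2\ \ge\ 0 .$$
So subtracting $Q_P$ decreases $\psi_z$ and its Hessian at $z$.

**Lemma 4.** *Let $A$ be nonsingular.*

*(i) For all $m\ge0$, $\int_Oh_m(\mathcal X_\varepsilon w)\,dz\ge|O|\,h_m(A)$.*

*(ii) If $\operatorname{ind}A\ne1$, then $\int_{O\setminus\Lambda(w)}h_1(\mathcal X_\varepsilon w)\,dz\ge|O|\,h_1(A)$. Equality holds if $A>0$.*

*Proof.* Outside $O$, the map $G$ coincides with the map $G_0$ built from $Q_A$, which is a diffeomorphism of $\mathbb R^n$. So $G$ is proper. By Sard's theorem, for almost every $y$ the function $\Psi^y$ has finitely many critical points, all nondegenerate.

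Along a local branch $(t(y),x(y))$ of critical points, the critical value has $y$-gradient $-e^{t/\varepsilon}(1,x)$. These gradients differ on different branches. Hence the critical values are distinct for almost every $y$.

Fix such a $y$. Let $c_i$ be the number of critical points of index $i$, and let $k=\operatorname{ind}A$. Take a box $\Sigma=[-T,T]\times[-R,R]^d$ with $R$ large and $T\gg R^2$. We choose it so that its interior contains $\overline O$, all critical points, and a connecting path for each critical point that is a loop point.

On the two faces normal to the $i$th axis, the outward derivative of $\Psi^y$ has the sign of $A_i$. Thus the flow of $-\nabla\Psi^y$ exits transversally through the union $\Sigma^-$ of the closed faces with $A_i<0$, and it enters through the other faces. The pair $(\Sigma,\Sigma^-)$ is homotopy equivalent to a $k$-ball and its boundary.

Apply Morse theory to the sets $\Sigma^-\cup\{z\in\Sigma:\Psi^y\le s\}$, using the flow stopped on $\Sigma^-$; see [Mi, §§3, 5] and [Co]. As $s$ increases, these sets grow from $\Sigma^-$ to $\Sigma$. Up to homotopy, one $i$-cell is attached at each critical point of index $i$. The strong Morse inequalities give
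$$\sum_{i\le m}(-1)^{m-i}c_i\ge(-1)^{m-k}\mathbf 1\{k\le m\}.\tag{3.2}$$

Next we count components. The set $\Sigma^-$ is empty if $k=0$ and connected if $k\ge2$. So for $k\ne1$, exactly $c_0-\mathbf 1\{k=0\}$ of the $1$-cells merge two components. By the choice of $\Sigma$, a loop point does not merge components. If $k=0$, the converse also holds: a critical point of index $1$ that does not merge components is a loop point. Hence the number $c_1'$ of critical points of index $1$ outside $\Lambda(w)$ satisfies
$$c_1'-c_0\ge-\mathbf 1\{k=0\},\quad\text{with equality if }k=0.\tag{3.3}$$

Each of (3.2) and (3.3) has the form $\sum_{G(z)=y}e(z)\ge e_A$, where the weight $e(z)$ equals $e_A$ for $z\notin O$. Therefore
$$\sum_{z\in O,\ G(z)=y}e(z)\ge e_A\mathbf 1_{G_0(O)}(y).$$
Integrate in $y$, using the area formula and $|G_0(O)|=|O|\,|\det A|$. This gives (i) and (ii). ∎

Let $\varepsilon\to0$ in (i). We can then pass from compactly supported to periodic $\phi$ by cutting off in a layer of width one at the boundary of a large box. This gives
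$$\langle h_m(A+\mathcal X\phi)\rangle\ge h_m(A),\qquad\langle\det(A+\mathcal X\phi)\rangle=\det A.\tag{3.4}$$
The second relation is the first one with $m=n$ and $m=n+1$.

## 4. Proof of Proposition 2 for $d<p<d+1$

It suffices to treat $\mathcal S_K$. Put
$$\kappa=\sqrt K,\qquad\alpha=n-p=\frac{2d}{\kappa+1}\in(0,1),\qquad\beta=\frac\alpha{2-\alpha},\qquad c=\kappa+1-d=\frac d\beta .$$
Let $P_k$ be the orthogonal projection onto the $(t,x_k)$-plane. For symmetric $n\times n$ matrices define
$$F(X)=\alpha(1-\alpha)\sum_{k=1}^d\int_0^\infty\big[h_1(X-sP_k)-h_1(X)\big]\,s^{-1-\alpha}\,ds .$$
The bracket is $O(s)$ near $0$, and $h_1(X-sP_k)=0$ for $s>|X|$. So $F$ is continuous and homogeneous of degree $p$. It vanishes when $\operatorname{ind}X\ge2$, and $F(I)>0$.

### The integral inequality

Let $w=Q_I+\phi$ be as in Section 3, and let $E=O\setminus\Lambda(w)$. For $s>0$, $s\ne1$, put $w_s=w-sQ_{P_k}$. The matrix $I-sP_k$ has index $0$ or $2$.

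By (3.1), $E\supset O\setminus\Lambda(w_s)$. On $\Lambda(w_s)$ we have $h_1(\mathcal X_\varepsilon w_s)\ge0$, since the index there is at least $1$. Hence Lemma 4(ii) gives
$$\int_Eh_1(\mathcal X_\varepsilon w-sP_k)\ge|O|\,h_1(I-sP_k),\qquad\int_Eh_1(\mathcal X_\varepsilon w)=|O|\,h_1(I).$$
The set $E$ does not depend on $s$ or $k$. We may therefore subtract, integrate in $s$ and sum over $k$, obtaining
$$\int_OF_+(\mathcal X_\varepsilon w)\ge\int_EF(\mathcal X_\varepsilon w)\ge|O|\,F(I).$$
Letting $\varepsilon\to0$ and passing to periodic $\phi$ gives
$$\langle F_+(I+\mathcal X\phi)\rangle\ge F(I).$$
Since $F\le N|X|^p$, Proposition 2 follows from the next lemma.

### The pointwise inequality

**Lemma 5.** *If $F(\tau,M)>0$, then $c\tau+\operatorname{tr}M_+-K\operatorname{tr}M_-\ge0$.*

*Proof.* By continuity we may assume that $X=(\tau,M)$ is nonsingular and that $\tau\eta_k\ne1$, where $\eta_k=(M^{-1})_{kk}$. Only the case $\operatorname{ind}X=1$ needs proof.

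We have $\det(X-sP_k)=\det M\,(\tau-s)(1-s\eta_k)$. The index of $X-sP_k$ is nondecreasing in $s$, so it becomes $2$ after the first positive zero $r$ of this polynomial. The $k$th integral is therefore
$$\det M\Big[\frac{\tau r^{-\alpha}}\alpha+\frac{(1+\tau\eta_k)r^{1-\alpha}}{1-\alpha}-\frac{\eta_kr^{2-\alpha}}{2-\alpha}\Big].$$
Its contribution to $F$ is
$$\det M\cdot\tau^{1-\alpha}(1+\beta\tau\eta_k)\quad\text{if }r=\tau,\qquad\det M\cdot\eta_k^\alpha(\tau+\beta/\eta_k)\quad\text{if }r=1/\eta_k .$$

*Case 1: $\tau<0$ and $M>0$.* Put $y_k=1/\eta_k$, so that $0<y_k\le M_{kk}$. By Chebyshev's sum inequality,
$$0<\sum_ky_k^{-\alpha}(\tau+\beta y_k)\le\Big(\sum_ky_k^{-\alpha}\Big)\Big(\tau+\frac\beta d\operatorname{tr}M\Big).$$
Hence $c\tau+\operatorname{tr}M>0$.

*Case 2: $\tau>0$.* Scale so that $\tau=1$. The eigenvalues of $M$ are $-\nu<0$ and $\lambda_1,\dots,\lambda_{d-1}>0$. We have $F=\det M\sum_kg(\eta_k)$, where
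$$g(\eta)=1+\beta\eta\quad(\eta\le1),\qquad g(\eta)=\eta^\alpha+\beta\eta^{\alpha-1}\quad(\eta\ge1).$$
The function $g$ is $C^1$. It is concave, since $g''=-\alpha(1-\alpha)\eta^{\alpha-3}(\eta-1)$ for $\eta>1$. Moreover,
$$g(1/\lambda)\ge1+\beta\,\frac{3-\lambda}{1+\lambda}\qquad(\lambda>0).\tag{4.1}$$
For $\lambda\ge1$ this is the inequality $(\lambda-1)^2\ge0$. For $\lambda<1$ it follows from equality at $\lambda=1$ and
$$\frac{d}{d\lambda}g(1/\lambda)=-\beta\lambda^{-1-\alpha}\big(2-\alpha-(1-\alpha)\lambda\big)\le-\frac\beta\lambda\le-\frac{4\beta}{(1+\lambda)^2}.$$

The $\eta_k$ are doubly stochastic averages of the eigenvalues of $M^{-1}$. Since $\det M<0$ and $g$ is concave,
$$0>\sum_kg(\eta_k)\ge1-\frac\beta\nu+\sum_ig(1/\lambda_i).$$
Let $1-u$ be the mean of the $\lambda_i$, with $u=0$ if $d=1$. Let $\omega=(d-1)/\kappa$. Then $u<1$, and $\omega<1/2$ because $\kappa>2d-1$. By (4.1) and the convexity of its right side,
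$$\frac1\nu>\kappa\Big(1+\frac{\omega u}{1-u/2}\Big)\ge\kappa\Big(1+\frac{\omega u}{1-\omega u}\Big)=\frac K{c+\sum_i\lambda_i}.$$
Thus $c+\sum_i\lambda_i-K\nu>0$. ∎

## 5. Proof of Proposition 2 for $p<d$

Here $d\ge3$. Let $j=\lfloor p\rfloor$, so that $2\le j\le n-2$.

Write $\sigma_k$ for the elementary symmetric functions, and let $\Gamma_j=\{\sigma_1,\dots,\sigma_j>0\}$. Entries of vectors are listed in decreasing order unless stated otherwise. We use two standard facts about $\mu\in\mathbb R^l$.

- If $\mu\in\Gamma_j$, then any $l-j+1$ entries have positive sum. In particular $\mu_j>0$, and $|\mu_i|\le l\mu_j$ for $i\ge j$.
- If $\sigma_i(\mu)=\sigma_{i+1}(\mu)=0$, then $\mu$ has fewer than $i$ nonzero entries.

### 5.1 The integrand

For $\mu\in\mathbb R^l$ with $\mu_j>0$, set
$$\Phi_p(\mu,r)=\sum_{k=0}^l(-1)^{k-j}\sigma_k(\mu)\frac{r^{p-k}}{p-k},\qquad F_p(\mu)=\Phi_p(\mu,\mu_j).$$
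This is the integrand of [CTW]. We use the same definition for other noninteger exponents, with $j$ always the integer part.

Regard $F_p$ as a function of $n\times n$ matrices through their eigenvalues. Splitting the integral at $s=\mu_j$ shows that
$$F_p(X)=\int_0^\infty\Big[h_{n-j}(X-sI)-\sum_{k>j}(-1)^{k-j}\sigma_k(X)s^{n-k}\Big]s^{p-n-1}\,ds .$$
The integral converges absolutely, and locally uniformly on $\{\mu_j>0\}$. Apply (3.4) with $A=(1-s)I$. Its second relation shows that $\langle\sigma_k(I+\mathcal X\phi)\rangle=\sigma_k(I)$. Its first relation then gives
$$\langle F_p(I+\mathcal X\phi)\rangle\ge F_p(I)\tag{5.1}$$
whenever $\phi$ is smooth and periodic and the spectrum of $I+\mathcal X\phi$ stays in $\Gamma_j$.

We need one explicit value. Let $j\le l-2$, $\alpha=l-p$ and $u,v\le1$. Then $F_p(1,\dots,1,u,v)$ is $(-1)^{l-j}$ times the analytic continuation in $\alpha$ of
$$\int_0^1(u-s)(v-s)(1-s)^{l-2}s^{-1-\alpha}\,ds .$$
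The recursion for the Beta function gives
$$F_p(1,\dots,1,u,v)=\frac{|B(-\alpha,l-1)|}{p(p-1)}\,\Pi(u,v),\tag{5.2}$$
$$\Pi(u,v)=\alpha(\alpha-1)+\alpha p(u+v)+p(p-1)uv .$$
In particular $F_p(I)>0$. The condition $\Pi>0$ reads
$$(\alpha+(p-1)u)(\alpha+(p-1)v)>\alpha(l-1)/p .$$
Let $Y$ be the convex component of this set on which both factors are positive.

### 5.2 A convex cone

**Lemma 6.** *There is an open convex permutation-invariant cone $\Omega$, with $(0,\infty)^n\subset\Omega\subset\Gamma_j$, such that:*

*(i) $\widetilde F=(F_p)_+\mathbf 1_\Omega$ is continuous on $\mathbb R^n$;*

*(ii) for $u,v\le1$, we have $(1,\dots,1,u,v)\in\Omega$ if and only if $(u,v)\in Y$.*

*Proof.* **Step 1: three variables.** Let $q=p-j+1\in(1,2)$ and
$$\Omega_3=\{y\in\mathbb R^3:\sigma_1(y)>0,\ F_q(y)>0\}.$$
In this step $\Pi$ and $Y$ refer to $l=3$, the exponent $q$, and $\alpha=3-q$. Normalize $y=(1,u,v)$ with $v\le u\le1$.

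On the line $u+v=-1$ we have $\Pi\le(q-1)(q/4-2\alpha)<0$. The component of $\{\Pi>0\}$ other than $Y$ lies in $\{u,v<-1\}$. Hence $y\in\Omega_3$ exactly when $(u,v)\in Y$, and
$$\overline{\Omega_3}\cap\{\sigma_1=0\}=\{0\}.\tag{5.3}$$

At a point of $\partial Y$ with $v\le u\le1$ we have $-\alpha/q\le v<0$. The tangent line there is given by the linear form $g_1y_1+g_2y_2+g_3y_3$, where
$$g_2=\Pi_u,\qquad g_3=\Pi_v,\qquad g_1=-ug_2-vg_3=\alpha(\alpha-1)-q(q-1)uv .$$
Clearly $0<g_2\le g_3$. The two expressions for $g_1$ show that $g_1>0$, for $u\le0$ and for $u\ge0$ respectively. Finally,
$$g_2-g_1=(q-1)\big(2\alpha+qv(1+u)\big)\ge0 .$$
A linear form with increasing weights, applied to the decreasing rearrangement of $y$, is a concave function of $y$. The cone $\Omega_3$ is the set where all these concave functions are positive. So it is convex and contains $(0,\infty)^3$.

**Step 2: two reductions.** For $\mu\in\mathbb R^l$ consider the following quadratic forms on $\{\xi\in\mathbb R^l:\sum\xi_i=0\}$:
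$$\sum_i\mu_i\xi_i^2,\qquad\min_{s\in\mathbb R}\sum_i\mu_i(\xi_i-s)^2 .$$
The second is defined when $\sigma_1(\mu)>0$. It is given by the matrix $\operatorname{diag}\mu-\mu\mu^T/\sigma_1(\mu)$, which annihilates $(1,\dots,1)$. Let $\mathsf C\mu$ and $\mathsf S\mu$ in $\mathbb R^{l-1}$ be the eigenvalues of the two forms. Computing principal minors gives
$$\sigma_k(\mathsf C\mu)=\frac{l-k}l\,\sigma_k(\mu),\qquad\sigma_k(\mathsf S\mu)=(k+1)\frac{\sigma_{k+1}(\mu)}{\sigma_1(\mu)}.\tag{5.4}$$

In the rest of this step, $p>1$ is any noninteger with integer part $j\le l-2$. Statements about $\mathsf S$ require $j\ge2$. Let $\mu\in\Gamma_j$. By (5.4), $\mathsf C\mu\in\Gamma_j$ and $\mathsf S\mu\in\Gamma_{j-1}$. Since $\sum_k(-1)^k\sigma_k(\mu)\mu_j^{-k}=0$, (5.4) also gives
$$F_p(\mu)=\frac l{l-p}\,\Phi_p(\mathsf C\mu,\mu_j)=\frac{\sigma_1(\mu)}p\,\Phi_{p-1}(\mathsf S\mu,\mu_j).$$

By interlacing, both $\nu=\mathsf C\mu$ and $\nu=\mathsf S\mu$ satisfy $\nu_j\le\mu_j\le\nu_{j-1}$, with $\nu_0=\infty$. We have
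$$\partial_r\Phi_p(\nu,r)=(-1)^jr^{p-l}\prod_i(r-\nu_i).$$
So for positive $r\in[\nu_j,\nu_{j-1}]$, the function $\Phi_p(\nu,r)$ decreases and $\Phi_{p-1}(\nu,r)$ increases. Therefore
$$F_p(\mu)\le\frac l{l-p}F_p(\mathsf C\mu),\qquad F_p(\mu)\le\frac{\sigma_1(\mu)}pF_{p-1}(\mathsf S\mu).\tag{5.5}$$
If the $l-2$ largest entries of $\mu$ equal $1$, then so do the $l-3$ largest entries of $\nu$. In that case equality holds for $\mathsf S$, and it holds for $\mathsf C$ when $j\le l-3$.

**Step 3: the cone.** Return to the original $p$ and $j$. Define
$$\mathsf R=\mathsf C^{\,n-j-2}\mathsf S^{\,j-1}:\Gamma_{j-1}\to\mathbb R^3,\qquad\Omega=\mathsf R^{-1}(\Omega_3).$$
By (5.4), $\sigma_k(\mathsf R\mu)$ is a positive constant times $\sigma_{j-1+k}(\mu)/\sigma_{j-1}(\mu)$ for $k\le3$. So $\Omega\subset\Gamma_j$.

Suppose a cone is open, convex, permutation-invariant and contains the positive orthant. The quadratic forms with spectrum in that cone form a convex set [Da], and this set is stable under adding nonnegative forms. Both forms of Step 2 are concave in $\mu$, and they are positive definite when $\mu>0$. Hence the preimages of the cone under $\mathsf C$ and $\mathsf S$ have the same four properties. It follows that $\Omega$ has them.

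By (5.5), $F_p\le0$ on $\Gamma_j\setminus\Omega$. We claim that
$$\mu\in\overline\Omega,\ \mu_j>0\quad\Longrightarrow\quad\mu\in\Gamma_j.\tag{5.6}$$
Such a $\mu$ has at least $j$ nonzero entries. If $\sigma_i=0$ for some $i<j$, Maclaurin's inequality gives $\sigma_{i+1}=0$, which is impossible. So $\mu\in\Gamma_{j-1}$. If $\sigma_j=0$, then (5.3) gives $\mathsf R\mu=0$. Then $\sigma_{j+1}=0$, which is again impossible. This proves (5.6).

Thus $\widetilde F$ is continuous at the points of $\partial\Omega$ where $\mu_j>0$. At the other boundary points, continuity follows from the bound $|F_p(\mu)|\le N|\mu|^{j-1}\mu_j^{p-j+1}$ on $\Gamma_j$. This bound holds term by term, because $|\mu_i|\le n\mu_j$ for $i\ge j$. This proves (i).

For (ii), let $\mu=(1,\dots,1,u,v)\in\Gamma_j$ with $u,v\le1$. Equality holds at every step of the reduction, so $\mu\in\Omega$ if and only if $\Pi(u,v)>0$. By (5.6), the slice of $\Omega$ is relatively open and closed in $\{\Pi>0,\ u,v\le1\}$. It is convex and contains $(1,1)$, so it equals $Y\cap\{u,v\le1\}$. ∎

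### 5.3 Removing the constraint

Let $\mathcal K$ be the open convex cone of block matrices $(\tau,M)$ with spectrum in $\Omega$. We show that for **every** smooth periodic $\phi$,
$$\langle\widetilde F(I+\mathcal X\phi)\rangle\ge F_p(I).\tag{5.7}$$

Call a continuous function $v$ *admissible* if $I+\mathcal Xv\in\overline{\mathcal K}$ in the sense of distributions. This is a local property. It is preserved by translations, convex combinations, mollification and uniform limits.

It is also preserved by maxima. For smooth admissible $v_1,v_2$, let $v=\eta\log(e^{v_1/\eta}+e^{v_2/\eta})$. Then $\mathcal Xv$ is a convex combination of $\mathcal Xv_1$ and $\mathcal Xv_2$ plus a nonnegative matrix. Now let $\eta\to0$.

Let $v$ be the supremum of all periodic admissible functions below $\phi$. Comparison with translates shows that $v$ is Lipschitz. It is then a uniform limit of finite maxima, so it is admissible. For a suitable $N=N(\phi)$ and any $h\in\mathbb R^n$, the function
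$$\tfrac12\big(v(\cdot+h)+v(\cdot-h)\big)-N|h|^2$$
is admissible and lies below $\phi$. So it lies below $v$, which means that $v$ is semiconcave. Since $v_t$ is bounded and $\operatorname{tr}(I+\mathcal Xv)\ge0$, it follows that $\mathcal Xv\in L_\infty$.

Almost everywhere on $\{v=\phi\}$ we have $\mathcal Xv=\mathcal X\phi$. We claim that $I+\mathcal Xv\in\partial\mathcal K$ almost everywhere on $\{v<\phi\}$.

Otherwise there is a point $(\bar t,\bar x)$ in $\{v<\phi\}$ at which $v$ is twice differentiable and $I+\mathcal Xv\in\mathcal K$. Take the Taylor polynomial of $v$ there of parabolic degree two, and add
$$\eta\big(r^2-|x-\bar x|^2-|t-\bar t|\big).$$
For small $\eta>0$ the resulting function is admissible, and it exceeds $v$ at $(\bar t,\bar x)$. For small $r$ it lies below $\phi$ on the cylinder $\{|x-\bar x|\le2r,\ |t-\bar t|\le4r^2\}$, and strictly below $v$ on the boundary of this cylinder. Taking its maximum with $v$ in the cylinder and in its periodic copies contradicts the definition of $v$.

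Hence $\widetilde F(I+\mathcal Xv)\le\widetilde F(I+\mathcal X\phi)$ almost everywhere. Apply (5.1) to $(1-\eta)v_\eta$, where $v_\eta$ is a mollification of $v$, and let $\eta\to0$. Lemma 6(i) and dominated convergence give (5.7).

### 5.4 Locating the cone

Since $\widetilde F\le N|X|^p\mathbf 1_{\mathcal K}$, it remains to find $c>0$ such that
$$c\tau+\min_{a\in\mathcal A}a:M\ge0\quad\text{on }\mathcal K.\tag{5.8}$$

From now on $\alpha=n-p$. Let $(u,v)\in\partial Y$ with $u,v<1$. Take a supporting functional of $\Omega$ at $(1,\dots,1,u,v)$ and average it over permutations of the first $d-1$ coordinates. By Lemma 6(ii), its restriction to the slice defines the tangent to $\partial Y$. So for $\mu\in\Omega$, with entries in any order,
$$\frac{-u\Pi_u-v\Pi_v}{d-1}\,(\mu_1+\dots+\mu_{d-1})+\Pi_u\,\mu_d+\Pi_v\,\mu_{d+1}\ge0 .$$
Here $\Pi_u=p(\alpha+(p-1)v)$ and $\Pi_v=p(\alpha+(p-1)u)$. By continuity, $u=1$ is also allowed.

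By (1.1), $\sqrt K=(2d-\alpha)/\alpha$ if $p>d-1$, and $K=p(d-1)/(d-p)$ if $p<d-1$. Substitution gives the following points of $\partial Y$ and the corresponding three weights, up to a positive factor.

| Range of $p$ | Point $(u,v)$ | Weights |
|---|---|---|
| any | $(1,\ -\alpha/p)$ | $1,\ \ 1,\ \ dp/\alpha$ |
| $p>d-1$ | $\big((2-\alpha)/p,\ -1/\sqrt K\big)$ | $1,\ \ dp/\alpha,\ \ K$ |
| $p<d-1$ | $\big(0,\ -(d-p)/p\big)$ | $1,\ \ \frac{d(d-1)}{\alpha(d-p)},\ \ K$ |

Let $c$ be the middle weight in the second or third row, according to $p$. That row gives
$$c\tau+\operatorname{tr}M+(K-1)\lambda_{\min}(M)\ge0 .$$
We have $1\le c\le dp/\alpha$; in the third row this uses $d-1\le p(d-p)$. Combining the first row with $\tau+\operatorname{tr}M>0$ therefore gives
$$c\tau+\operatorname{tr}M\ge0 .$$
These two inequalities are (5.8) for $\mathcal P_K$. They also give (5.8) for $\mathcal S_K$ when $M$ has at most one negative eigenvalue.

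It remains to treat $\mathcal S_K$, with $p>d-1$, when $M$ has more negative eigenvalues. Here $1<\alpha<2$, and any three eigenvalues of $X\in\mathcal K$ have positive sum. So $M$ has exactly two negative eigenvalues. Write their sum as $-\nu$. Then $\tau>\nu$.

Let $\bar\mu$ be the mean of the other $d-1$ eigenvalues of $X$. By symmetry and convexity of $\Omega$, we have $(v,v)\in Y$ for $v=-\nu/(2\bar\mu)$. Since also $(0,0)\in Y$,
$$0<\Pi(s,s)\le(ps+\alpha)^2-\alpha\qquad(v\le s\le0).$$
Thus $p|v|<\alpha-\sqrt\alpha\le\alpha^2/6$, that is, $\bar\mu\ge3p\nu/\alpha^2$. Consequently
$$c\tau+\operatorname{tr}M_+=(d-1)\bar\mu+(c-1)\tau\ge\nu\Big[\frac{3p(d-1)}{\alpha^2}+\frac{dp}\alpha-1\Big].$$
The bracket exceeds $K=(2d-\alpha)^2/\alpha^2$. Indeed, $\alpha^2$ times the difference equals
$$(\alpha-1)(dp+3)+d-2\alpha^2\ \ge\ 9\alpha-6-2\alpha^2\ >\ 0,$$
where we used $d\ge3$ and $p\ge2$. This proves (5.8) and completes the proof of Proposition 2. ∎

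## 6. Proof of Theorem 1(a) and (b)

Let $f\ge0$ be smooth, bounded together with its derivatives, and zero for large $|t|$. Denote by $U=\mathcal Uf$ the bounded solution of
$$U_t+\max_{a\in\mathcal A}a:D^2U+f=0\quad\text{in }\mathbb R^{d+1}$$
that vanishes for large $t$. We use the following standard facts [K3, Li].

- The solution exists and is nonnegative. It is of class $C^{1,2}$, with $U_t$, $DU$ and $D^2U$ bounded.
- By the comparison principle, $\mathcal U$ is monotone and subadditive, and $\mathcal Uf(t,x)$ depends only on the values of $f$ at later times.
- Where $f=0$, the Krylov–Safonov Harnack inequality and the Evans–Krylov interior estimates apply.

Fix $p>p_0$ and put $\vartheta=2-(d+2)/p>0$.

**Step 1: a bound at some point.** Let $f$ be supported in $[-\frac14,\frac14]^n$, and let $Z=[-\frac12,-\frac38]\times[-\frac12,\frac12]^d$. We claim that
$$\min_Z\mathcal Uf\le N\|f\|_p.\tag{6.1}$$

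Let $\tilde f$ be the $\mathbb Z^d$-periodization of $f$ in $x$. Put $V=\mathcal U\tilde f\ge\mathcal Uf$ and $m_0=\min_ZV$. Take a smooth nondecreasing $\zeta(t)$ that is $0$ near $t=-\frac12$ and $1$ for $t\ge-\frac38$. For $|t|\le\frac12$ set $w=\zeta\,(m_0-V)$.

Then $w=0$ near $t=-\frac12$ and $w=m_0$ near $t=\frac12$. So $w-m_0t$ extends to a periodic $C^{1,2}$ function. Moreover,
$$H(\mathcal Xw)=\zeta'(m_0-V)+\zeta\tilde f\le\tilde f .$$
Corollary 3 gives $m_0\le N\|f\|_p$, which proves (6.1).

**Step 2: a bound at every point.** Choose a smooth function $0\le\chi\le1$ with the following properties:

- it is supported in $[-\frac14,\frac14]^n$;
- it vanishes on the half-cylinder $\{t<\frac1{200},\ |x|<\frac1{200}\}$;
- it equals $1$ on $\{t\ge0,\ \frac1{10}\le\max(\sqrt t,|x|)\le\frac15\}$.

For any $f$, the function $\mathcal U(\chi f)$ solves the homogeneous equation in the union of this half-cylinder and $\{t<-\frac14\}$. A Harnack chain running backward in time from the origin to $Z$, followed by (6.1), gives
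$$\mathcal U(\chi f)(0)\le N\min_Z\mathcal U(\chi f)\le N\|f\|_p .$$
For $\chi_k(t,x)=\chi(4^kt,2^kx)$, scaling gives $\mathcal U(\chi_kf)(0)\le N2^{-k\vartheta}\|f\|_p$.

We have $\sum_{k\in\mathbb Z}\chi_k\ge1$ on $\{t\ge0\}\setminus\{0\}$. Also, the values of $f$ for $0\le t\le\eta$ contribute at most $\eta\sup f$ to $\mathcal Uf(0)$. Since $\vartheta>0$, we can sum over $k$. After a translation we find that, if $f$ is supported in a translate of $\overline{C_r}$, then
$$\mathcal Uf\le Nr^\vartheta\|f\|_p\tag{6.2}$$
on that cylinder. By the maximum principle, (6.2) holds everywhere.

Now let $f\in C_c^\infty((0,1)\times\mathbb R^d)$, $f\ge0$. Split it by a partition of unity into pieces $f_k$ supported within a fixed distance of the points $k\in\mathbb Z^d$. For large $N'$, the function $\exp(-N't-\sqrt{1+|x-k|^2})$ is a supersolution of the homogeneous equation. Comparison and (6.2) give $\mathcal Uf_k\le Ne^{-|x-k|}\|f\|_p$ for $0\le t\le1$. Summing and rescaling, we obtain
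$$\sup\mathcal Uf\le NT^{\vartheta/2}\|f\|_p\qquad\text{for }0\le f\in C_c^\infty((0,T)\times\mathbb R^d).\tag{6.3}$$
By Itô's formula, this already proves (a) for zero drift.

**Step 3: a gradient estimate.** Let $p_0<p<d+2$ and $1/\hat p=1/p-1/(d+2)$. We claim that for $0\le f\in C_c^\infty$,
$$\|D\,\mathcal Uf\|_{\hat p}\le N\|f\|_p.\tag{6.4}$$

Fix $q\in(p_0,p)$ and a point $z=(t,x)$. Let $U=\mathcal Uf$ and $Z_r=(t-r^2,t+r^2)\times B_r(x)$. Put
$$\omega(r)=\frac1r\inf_\ell\sup_{Z_r}|U-\ell|,\qquad A(r)=\Big(\frac1{|Z_{2r}|}\int_{Z_{2r}}f^q\Big)^{1/q},$$
where $\ell$ runs over affine functions of the space variable.

Let $\zeta$ be a cutoff equal to $1$ on $Z_r$ and supported in $Z_{2r}$. The function $V=\mathcal U((1-\zeta)f)$ solves the homogeneous equation in $Z_r$. By (6.2) with exponent $q$, we have $0\le U-V\le Nr^2A(r)$. The interior estimates for $V-\ell$ then give, for a fixed small $\rho$,
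$$\omega(\rho r)\le\tfrac12\omega(r)+NrA(r).$$

Sum this over $r=\rho^k$, $k\in\mathbb Z$. The sum of the $\omega(r)$ is finite because $\omega(r)=O(\min(r,1/r))$. The slopes of the best affine approximations tend to $DU(z)$ as $r\to0$ and to $0$ as $r\to\infty$, and consecutive slopes differ by at most $N\omega(r)$. Hence
$$|DU(z)|\le N\sum_{r=\rho^k}rA(r).$$

We finish as in Hedberg [He]. Let $g(z)=\sup_rA(r)$. Since also $A(r)\le Nr^{-(d+2)/p}\|f\|_p$, we get
$$|DU|\le Ng^{p/\hat p}\|f\|_p^{1-p/\hat p}.$$
The maximal theorem gives $\|g\|_p\le N\|f\|_p$, and (6.4) follows.

**Step 4: the drift.** By interpolation with the trivial bound for $p=\infty$, we may assume that $p\le d+1$. Let $\gamma_k$ be the first time at which $\int_0^t|b_s|\,ds=k$. Krylov's estimate for semimartingales ([K2]; see also [K6]) gives
$$E\int_0^{T\wedge\gamma_k}f(t,x_t)\,dt\le N(d,K,k,T)\|f\|_{d+1}.$$
We use this only to know that a certain constant is finite.

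Split $(0,T)$ into intervals $\Delta$ on which $\|\mathfrak b\|_{L_{d+2}(\Delta\times\mathbb R^d)}$ is small. By (6.4) and Hölder's inequality, we can arrange that
$$\|\mathbf 1_\Delta\,\mathfrak b\,D\,\mathcal Uf\|_s\le\tfrac12\|f\|_s\qquad\text{for }s=p\text{ and }s=d+1 .$$
The number of intervals is bounded in terms of $d,K,p$ and $\|\mathfrak b\|_{d+2}$.

Fix one interval and put
$$\mathfrak m(f)=E\int_\Delta\mathbf 1_{t<\gamma_k}f(t,x_t)\,dt,\qquad\|f\|_{(\eta)}=\|f\|_p+\eta\|f\|_{d+1}.$$
For $\eta>0$, the best constant $N_\eta$ in $\mathfrak m(f)\le N_\eta\|f\|_{(\eta)}$ is finite. For $0\le f\in C_c^\infty(\Delta\times\mathbb R^d)$, Itô's formula for $U=\mathcal Uf$ and (6.3) give
$$\mathfrak m(f)\le\sup U+\mathfrak m(\mathfrak b|DU|)\le NT^{\vartheta/2}\|f\|_p+\tfrac12N_\eta\|f\|_{(\eta)} .$$
By density, $N_\eta\le2NT^{\vartheta/2}$. Let $\eta\to0$ and $k\to\infty$, and sum over the intervals. Monotone convergence extends the bound to all Borel $f\ge0$. This proves (a).

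**Step 5: the maximum principle.** By Hölder's inequality we may assume that $p\le d+1$. If $u$, $a$ and $b$ are smooth, then (b) follows from (a) and Itô's formula for the diffusion with generator $L$, stopped on leaving $C_R$.

Since $\mathcal A$ is convex, mollification extends (b) to measurable $a$ and $b$. Finally, approximate $u$ in $W^{1,2}_p(C_R)$. Parabolic Sobolev embedding gives uniform convergence of $u$ and convergence of $Du$ in $L_{\hat p}$. Hence $Lu$ converges in $L_p$, and (b) follows. ∎

## 7. Proof of Theorem 1(c)

For smooth data and zero drift, (a) implies (b) for any $p$. Also, (b) for one exponent implies (b) for all larger exponents. So it suffices to disprove (b) for $p=p_0$, $\mathcal A=\mathcal P_K$, $b=0$, and smooth $u$ and $a$ on $\overline{C_1}$.

If $p_0=1+d/2$, take $a=I$. The heat kernel is not in $L_{1+2/d}$ near its pole, so (b) fails for heat potentials of functions concentrated there.

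Now let $p=p_0=p_*(K)>1$, and suppose that (b) holds. By mollification it holds for measurable $a$ as well. The argument below is a dual form of Faraco's staircase laminates [Fa]. For diagonal $A$ define
$$\mathcal J(A)=\inf_{\phi\in C_c^\infty(C_1)}\frac1{|C_1|}\int_{C_1}H(A+\mathcal X\phi)_+^p\,dz .$$
Then $0\le\mathcal J\le H_+^p$, and $\mathcal J$ is homogeneous of degree $p$.

**$\mathcal J$ is convex in each diagonal entry.** Let $A=\lambda A'+(1-\lambda)A''$, where $A'$ and $A''$ differ in one entry. Use oscillations $k^{-1}\zeta(kt)$ or $k^{-2}\zeta(kx_i)$, with $\zeta$ smooth and periodic, multiplied by a cutoff. They produce $\phi\in C_c^\infty(C_1)$ with two properties:

- $A+\mathcal X\phi$ is bounded in terms of $A'$ and $A''$ only;
- $A+\mathcal X\phi$ equals $A'$ and $A''$ on open sets whose relative measures are arbitrarily close to $\lambda$ and $1-\lambda$.

Fill all but an arbitrarily small part of these sets with finitely many disjoint parabolically scaled copies of $C_1$. In each copy add a rescaled near-minimizer $r^2\phi'(t/r^2,x/r)$ for $A'$ or $A''$. This gives $\mathcal J(A)\le\lambda\mathcal J(A')+(1-\lambda)\mathcal J(A'')$. Being finite and separately convex, $\mathcal J$ is continuous.

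**$\mathcal J$ is positive at $A=(\theta,I)$,** where $\theta\ge0$ is a maximizer in (1.1). Given $\phi\in C_c^\infty(C_1)$, put
$$u=\frac{|x|^2/2+d(1-t)}{2d+1}-Q_A-\phi .$$
Then $u\le0$ on $\partial'C_1$ and $u(0)=d/(2d+1)$. Choose $a(z)$ measurably so that it attains the minimum in $H(A+\mathcal X\phi)$. Since $\operatorname{tr}a\ge d$, we have $Lu\ge-H(A+\mathcal X\phi)$. So (b) gives $\mathcal J(A)>0$.

**The contradiction.** Let $e_0,\dots,e_d$ be the diagonal matrix units. We have $H(A-l_ie_i)=0$ for
$$l_0=\theta+d,\qquad l_i=\frac{\theta+d-1+K}K\quad(i\ge1).$$
By (1.1), $\sum_iA_i/l_i=p$.

We have $\mathcal J(A-(l_i-\eta)e_i)=O(\eta^p)$, and $p>1$. So for a small fixed $\eta>0$,
$$s_i:=\frac{\mathcal J(A)-\mathcal J(A-(l_i-\eta)e_i)}{l_i-\eta}>\frac{\mathcal J(A)}{l_i}.$$
By separate convexity and continuity, forward difference quotients of $\mathcal J$ in the direction $e_i$ are at least $s_i-o(1)$ at points tending to $A$. Move from $A$ to $(1+h)A$ one coordinate at a time, and let $h\downarrow0$. Homogeneity gives
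$$p\,\mathcal J(A)\ge\sum_iA_is_i>\mathcal J(A)\sum_i\frac{A_i}{l_i}=p\,\mathcal J(A).$$
This contradiction completes the proof of Theorem 1. ∎
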